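\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{maintheorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\epsilon}

\begin{document}
\title[The phase transition in random induced subgraphs]
{The phase transition in random induced subgraphs of $n$-cubes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Keep each vertex of the binary $n$-cube independently with probability
$\lambda$, and put $N=2^n/n$. We locate a critical value
$\lambda_c=1/n+\Theta(n^{-2})$ and determine the sizes of the largest
components around it. Let $\eps\to0$ and $\eps^3N\to\infty$. For
$\lambda=(1+\eps)\lambda_c$ the largest component has $(2+o(1))\eps N$
vertices and the second largest has $(2+o(1))\eps^{-2}\log(\eps^3N)$.
The latter is also the size of the largest component for
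$\lambda=(1-\eps)\lambda_c$. The range of $\eps$ is optimal: for
$\eps=O(N^{-1/3})$ the largest components all have order $N^{2/3}$.
This improves a theorem of Reidys, which gives the size of the giant
component for $\eps\ge n^{-1/3+\delta}$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}
Ajtai, Koml\'os and Szemer\'edi \cite{AKS} proved that a giant component
appears when the \emph{edges} of the $n$-cube $Q_2^n$ are kept with
probability $(1+\eps)/n$. Bollob\'as, Kohayakawa and \L uczak \cite{BKL92}
allowed $\eps\to0$. Borgs, Chayes, van der Hofstad, Slade and Spencer
\cite{BCHSS} defined a critical probability through the expected component
size, and van der Hofstad and Nachmias \cite{HN} found the size of the giant
component all the way down to the critical window. Hulshof and Nachmias
\cite{HuN} obtained the order of the largest component below the window.
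Blanc-Renaudie, Broutin and Nachmias \cite{BBN} obtained the scaling limit
inside it.

We consider the random \emph{induced} subgraph $\Gamma$, in which vertices
are kept with probability $\lambda$. Put $N=2^n/n$. For $\lambda=(1+x)/n$
with small constant $x>0$, the giant component was found by Bollob\'as,
Kohayakawa and \L uczak \cite{BKL94}. Diskin and Krivelevich \cite{DK} showed
that the other components then have size $O(n/x^5)$; see \cite{DKM} for more
general regular graphs. Reidys \cite{R} proved that for
$n^{-1/3+\delta}\le x=o(1)$ there is a unique largest component, of size
$(2+o(1))xN$. To our knowledge this range has not been extended.

We treat the whole transition. Let $C_n^{(i)}$ be the $i$th largest
component, and let $\chi(\lambda)$ be the expected size of the component of a
vertex, given that this vertex is kept. Following \cite{BCHSS}, define
$\lambda_c$ by $\chi(\lambda_c)=N^{1/3}$.

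\begin{maintheorem}
For large $n$ we have
\begin{equation}\label{E:lc}
1+1/n\le n\lambda_c\le 1+111/n .
\end{equation}
Let $\eps\to0$ with $\eps^3N\to\infty$, and let $i$ be fixed.
\begin{enumerate}
\item[(a)] If $\lambda=(1+\eps)\lambda_c$, then a.s.
\[
|C_n^{(1)}|\sim2\eps N\qquad\text{and}\qquad
|C_n^{(i)}|\sim2\eps^{-2}\log(\eps^3N)\quad(i\ge2).
\]
\item[(b)] If $\lambda=(1-\eps)\lambda_c$, then a.s.\
$|C_n^{(i)}|\sim2\eps^{-2}\log(\eps^3N)$ for $i\ge1$.
\item[(c)] If $\lambda=(1+O(N^{-1/3}))\lambda_c$, then
$|C_n^{(i)}|/N^{2/3}$ and its reciprocal are tight for $i\ge1$.
\end{enumerate}
\end{maintheorem}

This is the behaviour established by Bollob\'as \cite{B} and \L uczak
\cite{L} for the Erd\H os--R\'enyi graph on $N$ vertices. By (c), the
condition $\eps^3N\to\infty$ cannot be weakened. By \eqref{E:lc} and (a),
Reidys' formula $|C_n^{(1)}|\sim2xN$ holds whenever $1/n\ll x\ll1$, and by
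monotonicity it fails for $x=c/n$, for every constant $c>0$. The edge
analogues of (b) and of the second half of (a) are mentioned as unresolved in
\cite{BBN}. We make no claim about the edge model.

In Section~\ref{S:prelim} we show that the subcritical connection probability
is at most a constant function plus a function of polynomial mass. The idea
of randomizing the first steps of a path comes from \cite{HN}. Here it loses
a power of $n$, which we recover from the symmetry of the cube. In
Section~\ref{S:expl} we explore $\Gamma$ by attaching one subcritical
subcomponent at a time. Subcritical components also serve as building blocks
in \cite{BBN}, and the encoding of components by a walk is classical
\cite{Al}. The main new step is Lemma~\ref{L:couple}, which compares our
exploration with a random walk up to exponentially small probabilities.
Sections~\ref{S:small}--\ref{S:final} deduce the theorem from it.

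\subsection{Notation and terminology}
The vertex set of $Q_2^n$ is $\mathbb F_2^n$, and $V=2^n$. We identify
$\Gamma$ with its vertex set. The set $\bar A$ consists of $A$ and all its
neighbours. The term ``a.s.'' means with probability tending to $1$, and
``$Y\sim y$ a.s.'' means that $Y/y\to1$ in probability. Throughout, $n$ is
large. For a function $f$ on the cube, $f(A)=\sum_{x\in A}f(x)$. Norms and
convolutions refer to counting measure, and $D$ is the uniform distribution
on the neighbours of $0$.

Let $C(x)$ be the component of $x$ in $\Gamma\cup\{x\}$. The \emph{hull}
$H(x)=\overline{C(x)}$ is the set of vertices joined to $x$ by a path with
interior in $\Gamma$ (this notion of connection is used in \cite{HM}). We put
$H(X)=\bigcup_{x\in X}H(x)$ and
\[
T(y)=\PP(y\in C(0)),\quad t=T-\one_{\{0\}},\quad \chi=\|T\|_1,\quad
h=\frac{\chi-1}{\lambda}.
\]
For $y\ne0$ we have $\PP(y\in H(0))=t(y)/\lambda$. Thus $h=\E|H(0)|-1$.

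The BK inequality states that increasing events occur disjointly with
probability at most the product of their probabilities. Russo's formula
states that the derivative of the probability of an increasing event is the
expected number of pivotal vertices. See \cite{G} for both. Considering the
first step of a path, we get
\begin{equation}\label{E:step}
t\le n\lambda\,D*T .
\end{equation}
If $y_1,\dots,y_r\in C(x)$, these vertices are joined to $x$ by disjoint,
possibly trivial, paths forming one of $(2r-3)!!$ binary trees. By BK,
$\E f(C(x))^r\le(2r-3)!!\,\chi^{r-1}\|T*f\|_\infty^r$ for $f\ge0$. This is
the tree-graph inequality of Aizenman and Newman \cite{AN}. In particular
\begin{equation}\label{E:tree}
\E|C(0)|^2\le\chi^3,\qquad
\E f(H(x))^r\le(r-1)!\,(2\chi)^{r-1}\big((n+1)\|T*f\|_\infty\big)^r .
\end{equation}
If we reveal $H(0)\setminus\{0\}$ vertex by vertex, then $|C(0)|-1$ is the
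number of successes in independent $\lambda$-trials up to the stopping time
$|H(0)|-1$. Wald's second identity and Chernoff's bound give, for
$0<\delta\le1$,
\begin{gather}
\E\big(|C(0)|-1-\lambda(|H(0)|-1)\big)^2\le\chi,\label{E:wald}\\
\PP\big(|H(0)|\le j,\ |C(0)|>1+(1+\delta)\lambda j\big)
\le e^{-\delta^2\lambda j/3}.\label{E:cher}
\end{gather}

\section{Preliminaries}\label{S:prelim}

Our first lemma is a vertex version of the triangle estimate of \cite{AN}.
Set
\[
\nabla=(D^{*2}*T^{*2})(0)+n\,(D^{*3}*T^{*3})(0).
\]

\begin{lemma}\label{L:diff}
For $0<n\lambda\le2$ we have
\[
1-9\nabla\le-\frac{d}{d\lambda}\frac1h\le1\qquad\text{and}\qquad
\E|C(0)|^2\ge(1-27\nabla)(\chi-1)^3 .
\]
\end{lemma}

\begin{proof}
Let $A_r$ be the expected number of tuples $(y_1,\dots,y_r)$ whose entries
lie in $r$ distinct components of $\Gamma\setminus\{0\}$, each adjacent to
$0$. Then $A_1=\chi-1\ge n\lambda$, and $A_2\le A_1^2$ by BK.

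A vertex $v$ is pivotal for $y\in H(0)$ exactly when, after adding $0$ and
$y$ to $\Gamma$, they lie in distinct components of $\Gamma\setminus\{v\}$
adjacent to $v$. Russo's formula gives $h'=A_2/\lambda^2$, that is,
$-(1/h)'=A_2/A_1^2$. Three vertices of a component are separated pairwise by
at most one vertex. Hence
$\lambda V\,\E|C(0)|^2=\E\sum_C|C|^3\ge\lambda VA_3$.

To bound $A_r$ from below, condition on the components of
$y_1,\dots,y_{r-1}$, with union $S$. The vertices outside $\bar S$ remain
independent. Discarding the paths from $0$ that meet $\bar S\setminus\{0\}$,
we see that the expected number of choices for $y_r$ is at least
$A_1-\chi\,t(\bar S)$. If $w\in\bar S\setminus\{0\}$, then there are $i<r$
and a vertex $z\neq0$ on a path from $0$ to $y_i$ such that the events
$z\in C(0)$, $y_i\in C(z)$, $w\in H(z)$ and $y_j\in C(0)$ ($j<r$, $j\ne i$)
occur disjointly. Therefore
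\[
A_r\ge A_{r-1}A_1-(r-1)A_1^{r-2}\chi^2
\big(t^{*2}(0)+t^{*3}(0)/\lambda\big).
\]
By \eqref{E:step} the last bracket is at most $(n\lambda)^2\nabla$. Since
$n\lambda\chi\le3A_1$, we obtain $A_2\ge(1-9\nabla)A_1^2$ and
$A_3\ge(1-27\nabla)A_1^3$.
\end{proof}

Define $\lambda_*$ by $\chi(\lambda_*)=N^{1/3}/10$, and put
\[
K=110,\qquad g=n^{K+5},\qquad m_0=\lceil n\log n\rceil,\qquad
G_0=\sum_{i=0}^{m_0-1}(1+K/n)^iD^{*i}.
\]
Then $(1+K/n)^{m_0}\le2n^K$ and $\|G_0\|_1\le n^{K+2}$. The steps of a closed
walk can be paired by direction, so for fixed $k$
\begin{equation}\label{E:return}
\|D^{*i}\|_\infty\le D^{*2k}(0)\le(2k-1)!!\,n^{-k}\qquad(i\ge2k).
\end{equation}

\begin{lemma}\label{L:two}
We have $1+1/n\le n\lambda_*\le1+K/n$. For $\lambda\le\lambda_*$,
\begin{gather}
T\le G_0+6n^K\chi/V,\label{E:rough}\\
\big\|\big(T-(1+n^{-1/4})\chi/V\big)_+\big\|_1\le g,\label{E:fine}\\
\nabla\le12/n+7\chi^3/N.\label{E:tri}
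\end{gather}
\end{lemma}

\begin{proof}
There are at most $n(n-1)^{i-1}$ paths of length $i$ from $0$. Hence
$\chi=O(n^2)$ when $n\lambda=1+1/n$, which gives the lower bound on
$\lambda_*$.

\emph{Step 1: a rough bound.} Let $n\lambda\le1+K/n$. The eigenvalues of $D$
are $1-2k/n$, with multiplicity $\binom nk$. Thus
$D^{*m_0}\le2(1+e^{-2m_0/n})^n/V\le3/V$, and $m_0$ iterations of
\eqref{E:step} give \eqref{E:rough}. By \eqref{E:return} with $k=3K+9$, walks
of length at least $2k$ contribute $O(n^{-3})$ to $(D^{*i}*G_0^{*i})(0)$ for
$i=2,3$. The shorter walks then give
\[
(D^{*2}*G_0^{*2})(0)+n(D^{*3}*G_0^{*3})(0)\le(1+9+o(1))/n .
\]
For nonnegative $f,f'$ and a constant $b\ge0$, telescoping with
$\min(f,f')$ shows that
\begin{equation}\label{E:tele}
f\le f'+b\quad\Longrightarrow\quad f^{*i}\le f'^{*i}+ib\|f\|_1^{i-1}.
\end{equation}
So $\nabla\le12/n$ as long as also $\chi\le N^{1/4}$. Since $h(0+)=n$,
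Lemma~\ref{L:diff} then gives $0<1/h\le1/n-(1-108/n)\lambda$, whence
$n\lambda\le1+109/n$. Thus $\chi$ reaches $N^{1/4}$ at some $\lambda_2$ with
$n\lambda_2\le1+109/n$.

Define $\lambda_1$ by $\chi(\lambda_1)=n^{K+4}$, and let
$\lambda_3=\lambda_2+2/h(\lambda_2)$. Then $n\lambda_3\le1+K/n$ and, by
Lemma~\ref{L:diff},
\begin{equation}\label{E:l3}
(\lambda_3-\lambda_1)h(\lambda_1)\le1+O(1/n).
\end{equation}

\emph{Step 2: smoothing.} Write $T_1,t_1$ for $T,t$ at $\lambda_1$. Put
$\mu=t_1/\|t_1\|_1$ and $\mu_0=\min(\mu,7n^K/V)$. By \eqref{E:rough},
$\|\mu-\mu_0\|_1\le1/n$. For $S\subset\{1,\dots,n\}$ let
$\hat\mu_0(S)=\sum_x\mu_0(x)(-1)^{\sum_{i\in S}x_i}$. Parseval's identity
gives $\sum_S\hat\mu_0(S)^2\le7n^K$. We claim that
$\hat\mu_0(S)=O(n^{-1/3})$ for $S\ne\varnothing$.

The function $\mu_0$ is constant on spheres around $0$, so $\hat\mu_0(S)$
depends only on $|S|$. For $K<|S|<n-K$ we get
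$\hat\mu_0(S)^2\le7n^K/\binom n{K+1}=O(1/n)$.

The spheres with radius outside $[n/2-n^{2/3},n/2+n^{2/3}]$ have $\mu_0$-mass
at most $14n^Ke^{-2n^{1/3}}$. On each of the other spheres, any $K$
coordinates are within $O(n^{-1/3})$ of independent fair bits in total
variation, and the parity of $x$ is constant. This settles the cases
$1\le|S|\le K$ and $1\le n-|S|\le K$.

Finally, by \eqref{E:step} the masses of $T_1$ on even and odd vertices
differ by at most $1+K\chi(\lambda_1)/n$. This settles $|S|=n$ and proves the
claim.

With $r=3K+3$, Fourier inversion now gives
$\mu_0^{*r}\le(1+O(n^{-1/3}))/V$. Moreover $\nu=\mu^{*r}-\mu_0^{*r}$ is
nonnegative and has mass at most $r/n$.

\emph{Step 3: the sharp bound.} For $\lambda\le\lambda_1$, \eqref{E:fine} is
trivial. For $\lambda_1\le\lambda\le\lambda_3$, write $\Gamma$ as the union
of independent random sets of densities $\lambda_1$ and
$(\lambda-\lambda_1)/(1-\lambda_1)$. Cut a path at its first step to a vertex
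outside the first set. BK and \eqref{E:l3} give $T\le T_1+\rho\,\mu*T$ with
$\rho\le1+O(1/n)$. Put $b=(1+n^{-1/4})\chi/V$ and $f=(T-b)_+$. After $r$
iterations we have, for some $F\ge0$ of mass $O(n^{K+4})$,
\[
T\le F+\rho^r\big(\nu*f+b\|\nu\|_1+(1+O(n^{-1/3}))\chi/V\big)
\le F+2\nu*f+b .
\]
Hence $f\le F+2\nu*f$, and $\|f\|_1\le2\|F\|_1\le g$. This proves
\eqref{E:fine} for $\lambda\le\lambda_3$.

Apply \eqref{E:tele} to $T\le f+b$ and then to $f\le G_0+6n^K\chi/V$. This
gives
\[
T^{*i}\le G_0^{*i}+6in^Kg^{i-1}\chi/V+2i\chi^i/V .
\]
So \eqref{E:tri} holds whenever $\lambda\le\min(\lambda_3,\lambda_*)$, and
then $-(1/h)'\ge1/2$. If $\lambda_*\ge\lambda_3$, integration over
$[\lambda_2,\lambda_3]$ would give $1/h(\lambda_3)\le0$. Thus
$\lambda_*<\lambda_3$, which completes the proof.
\end{proof}

\begin{lemma}\label{L:mom}
If $1\ll\chi(\lambda)\ll N^{1/3}$, then $n\lambda\to1$ and
\[
\E|H(0)|\sim n\chi,\qquad \E|H(0)|^2\sim n^2\chi^3,\qquad
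\lambda_*-\lambda\sim1/(n\chi).
\]
\end{lemma}

\begin{proof}
By \eqref{E:step}, $n\lambda\ge1-1/\chi$. Hence $n\lambda\to1$ and
$h\sim n\chi$. Since $\nabla\to0$, Lemma~\ref{L:diff} and \eqref{E:tree} give
$\E|C(0)|^2\sim\chi^3$, and \eqref{E:wald} transfers this to the hull. Define
$\lambda'$ by $\chi(\lambda')^2=\chi(\lambda)N^{1/3}$. We have
$-(1/h)'=1-o(1)$ on $[\lambda,\lambda']$ and $-(1/h)'\ge1/2$ on
$[\lambda',\lambda_*]$. Therefore $\lambda'-\lambda\sim1/h(\lambda)$ and
$\lambda_*-\lambda'\le2/h(\lambda')=o(1/h(\lambda))$.
\end{proof}

We shall start explorations at uniform vertices of the cube. The next lemma
relates these to uniform vertices of $\Gamma$. Call a set $A$ \emph{typical}
if $||A|-\lambda V|\le N^{3/5}$.

\begin{lemma}\label{L:sample}
Let $n\lambda\to1$ and $r\le N^{1/3}$. Let $X$ be a sequence of $r$
independent uniform vertices of the cube, independent of $\Gamma$. Let
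$\tilde X$ be a sequence of $r$ independent uniform vertices of $\Gamma$.
Uniformly over typical $A$ and sequences $\mathbf x$ of $r$ distinct vertices
of $A$,
\[
\PP(\Gamma\cup X=A,\ X=\mathbf x)\sim\PP(\Gamma=A,\ \tilde X=\mathbf x).
\]
In particular, $(\Gamma\cup X,X)$ and $(\Gamma,\tilde X)$ are at total
variation distance $o(1)$.
\end{lemma}

\begin{proof}
The ratio of the two sides is $(|A|/\lambda V)^r=1+o(1)$. Moreover a.s.\
$\Gamma$ is typical and the entries of $\tilde X$ are distinct.
\end{proof}

Note that $H(X)$ is unchanged when $\Gamma$ is replaced by $\Gamma\cup X$.

\section{Exploration by subcomponents}\label{S:expl}

In Sections~\ref{S:expl}--\ref{S:paths} we assume that
\begin{equation}\label{E:assume}
\eps\to0,\quad\Omega=\eps^3N\to\infty,\quad
\lambda=\big(1+(a+o(1))\eps\big)\lambda_*,\quad a\in\{-1,0,1\}.
\end{equation}
Passing to subsequences, we may assume that either $\eps\le n^{-400}$ for all
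$n$ (\emph{Case I}) or $\eps>n^{-400}$ for all $n$ (\emph{Case II}).

For $L\ge2$ define $\lambda_0$ by $\chi(\lambda_0)=1/(L\eps)$. Write
$\Gamma=\Gamma^0\cup\Sigma$, with independent random sets of densities
$\lambda_0$ and $q=(\lambda-\lambda_0)/(1-\lambda_0)$. For fixed $L$,
Lemma~\ref{L:mom} gives $q(h(\lambda_0)+1)\to1+a/L$. By a diagonal argument
we can let $L\to\infty$ so slowly that
\begin{equation}\label{E:L}
q(h(\lambda_0)+1)=1+(a+o(1))/L,\qquad
L\le\min(\log n,\log\Omega,\eps^{-1/2}).
\end{equation}
\emph{In these three sections $T,t,h,\chi,\nabla$ refer to $\lambda_0$, while
$C(x)$ and $H(x)$ refer to $\Gamma$.} Our units of time and space are
\[
\ell=n\eps^{-2},\qquad u=\ell/L .
\]
They satisfy $n\chi^2=u/L$, $\chi\ell=u/\eps$ and $\ell\Omega=\eps V$. Also
$q\sim\lambda_0/\chi$ and $qu\sim1/\eps$.

Put $G=(t-2\chi/V)_+$. By \eqref{E:fine} we have $\|G\|_1\le g$ and, for
$f\ge0$ and $|R|\le V/\chi$,
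\begin{equation}\label{E:conv}
\|T*f\|_\infty\le g\|f\|_\infty+2\chi\|f\|_1/V,\qquad
\|T*G*\one_R\|_\infty\le3g^2 .
\end{equation}

An \emph{exploration} builds sets
$\varnothing=R_0\subset R_1\subset\cdots$ of discovered vertices. Step $j$ is
of one of two kinds, chosen on the basis of the previous steps.
\begin{itemize}
\item A \emph{test} takes a vertex $v_j\in R_{j-1}$ not tested before. It
succeeds if $v_j\in\Sigma$.
\item A \emph{restart} takes a uniform vertex $v_j$ of the cube and succeeds
with probability $q$, independently of everything else. On success, $v_j$ is
called a \emph{root}.
\end{itemize}
If the step fails, $B_j=\varnothing$. Otherwise $B_j$ is the set of vertices
outside $R_{j-1}$ that are joined to $v_j$ by a path, possibly trivial, with
interior in $\Gamma^0\setminus R_{j-1}$. We put $R_j=R_{j-1}\cup B_j$.

To find $B_j$ one inspects $\Gamma^0$ only on $B_j$. We may therefore compute
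$B_j$ in a fresh copy of $\Gamma^0$, and let $\Gamma^0$ agree with this copy
on $B_j$. Let $B_j^*\supset B_j$ be the hull of $v_j$ in the copy, or
$\varnothing$ if the step fails. Let $\mathcal F_j$ be the history of the
first $j$ steps, copies included. Given $\mathcal F_j$, the states of
$\Gamma^0$ outside $R_j$ and of $\Sigma$ at untested vertices have their
original product law. The variables $\xi_j=|B^*_j|$ are i.i.d. We set
\[
U_j=|R_j|-j,\qquad W_j=\sum_{i\le j}(\xi_i-1)\ \ge\ U_j .
\]

By \eqref{E:L}, Lemma~\ref{L:mom} and \eqref{E:tree},
\[
\E\xi_1=1+(a+o(1))/L,\qquad\E\xi_1^2\sim u/L,\qquad
\E\xi_1^r\le2(r-1)!\,(3u/L)^{r-1}.
\]
So for $0<s=O(1/u)$ we have
\begin{equation}\label{E:third}
\E\big[(s\xi_1)^3e^{s\xi_1}\big]=O(1/(uL^2))=o(1/\ell).
\end{equation}
Taylor's formula now gives, for each fixed real $\theta$,
\begin{equation}\label{E:psi}
\psi(\theta):=\ell\log\E e^{\theta(\xi_1-1)/u}
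\longrightarrow a\theta+\theta^2/2 .
\end{equation}

A \emph{horizon} is an integer sequence $J$ with
$\ell\log\Omega\ll J\ll\ell\Omega$, which in Case II also satisfies
$J\le n^{O(1)}$. For example, $\lceil\ell\log^2\Omega\rceil$ is a horizon. We
measure how crowded a set $R$ is by
\[
\Phi(R)=\sum_{v\in R}\min\big(1,(t*\one_R)(v)\big).
\]

\begin{lemma}\label{L:couple}
Let $J$ be a horizon and let $\kappa>0$ be fixed. For large $n$, every
exploration and every $1\le x\le J/\ell$, the following holds with
probability at least $1-4e^{-x}$. For all $j\le J$, with $w_j=x+j/\ell$,
\[
|R_j|\le5\ell w_j,\qquad\Phi(R_j)\le\kappa uw_j,\qquad
W_j-U_j\le\kappa uw_j .
\]
\end{lemma}

\begin{proof}
It suffices to prove this with an absolute multiple of $\kappa$. Put
$s=1/(\kappa u)$, and write $\E_i$ for expectation given $\mathcal F_{i-1}$.
If $y_i\ge0$ is adapted, then
$\exp\sum_{i\le j}\big(sy_i-\E_i(e^{sy_i}-1)\big)$ is a supermartingale.
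Hence, with probability at least $1-e^{-x}$,
\begin{equation}\label{E:mart}
s\sum_{i\le j}y_i\le x+\sum_{i\le j}\E_i(e^{sy_i}-1)\qquad\text{for all }j.
\end{equation}
If $y_i\le\xi_i$, then $e^{sy_i}-1\le2sy_i+(s\xi_i)^3e^{s\xi_i}$. In that
case \eqref{E:third} and \eqref{E:mart} give
\begin{equation}\label{E:mart2}
\sum_{i\le j}y_i\le2\sum_{i\le j}\E_iy_i+\kappa uw_j\qquad\text{for all }j.
\end{equation}
We use at most four such events. Note that $j/L\le uw_j$.

The choice $y_i=\xi_i$ gives $|R_j|\le5\ell w_j\le10J$. Since
$\chi J/V=o(1/L)$, it follows that
\begin{equation}\label{E:global}
\chi|R_j|/V=o(1/L),\qquad\chi|R_j|^2/V=o(uw_j).
\end{equation}

\emph{The bound on $\Phi$ in Case I.} Put $z_i=(G*\one_{R_{i-1}})(B_i^*)$ if
$|R_{i-1}|\le V/\chi$, and $z_i=0$ otherwise. For two vertices discovered in
different steps we use $t\le G+2\chi/V$. When \eqref{E:global} holds, this
gives
\[
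\Phi(R_j)\le\sum_{i\le j}\Phi(B_i^*)+2\sum_{i\le j}z_i+2\chi|R_j|^2/V .
\]
Two distinct vertices of $B_i^*$ are joined to $v_i$ by a tree. Summing over
its branch point and using BK and \eqref{E:tri}, we get
\[
\E_i\Phi(B_i^*)\le\E_i\!\!\sum_{v,w\in B_i^*}\!\!t(v-w)
\le q\chi\Big(\frac{2t^{*2}(0)}{\lambda_0}
+\frac{t^{*3}(0)}{\lambda_0^2}\Big)=O(\nabla)=o(1/L).
\]
As $\Phi(B_i^*)\le\xi_i$, \eqref{E:mart2} bounds the first sum by
$2\kappa uw_j$.

Next let $b=3(n+1)g^2$. Then $sb\chi=O(\eps g^2)=o(1)$ and
$qsb\ell=O(L^2\eps g^2)=o(1)$. Wherever $v_i$ lies, \eqref{E:tree} and
\eqref{E:conv} give
\[
\E_i(e^{sz_i}-1)\le q\sum_{r\ge1}(sb)^r(2\chi)^{r-1}\le2qsb\le1/\ell .
\]
So $\sum_{i\le j}z_i\le\kappa uw_j$ by \eqref{E:mart}. Altogether
$\Phi(R_j)\le5\kappa uw_j$.

\emph{The bound on $\Phi$ in Case II.} This bound is deterministic. Fix an
integer $k\ge2K+6$ with $10J\le n^{k/2}$, and let $0<|R|\le10J$. By the
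spectral theorem, $(D^{*i}*\one_R)(R)/|R|$ is the $i$th moment of a
probability measure on $[-1,1]$. For $i\ge2k$ it is $O(n^{-k/2})$, by
\eqref{E:return}. For $1\le i<2k$ it is therefore $O(n^{-i/4})$, by Jensen's
inequality. Now \eqref{E:rough} gives
$\Phi(R)\le(t*\one_R)(R)=O(n^{-1/4})|R|$. As $L\le\log n$, we obtain
$\Phi(R_j)=o(uw_j)$.

\emph{The bound on $W_j-U_j$.} Let $d_i=|B_i^*\setminus B_i|$ and
$I_i=(t*\one_{R_{i-1}})(v_i)$. A vertex of $B_i^*\setminus B_i$ other than
$v_i$ either lies in $R_{i-1}$, or is reached in the copy through an interior
vertex in $R_{i-1}$. By BK,
\[
\E(d_i\mid\mathcal F_{i-1},v_i)\le q(1+I_i/\lambda_0+I_ih)\le q+2I_i .
\]
This expectation is also at most $\E\xi_i\le2$. Tested vertices are distinct,
so the sum of $\min(1,I_i)$ over the tests $i\le j$ is at most $\Phi(R_j)$.
For a restart, $\E_iI_i\le\chi|R_{i-1}|/V=o(1/L)$. Since $q=o(1/L)$, we get
$\sum_{i\le j}\E_id_i\le2\Phi(R_j)+o(j/L)$. Finally, \eqref{E:mart2} gives
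$W_j-U_j=\sum_{i\le j}d_i\le22\kappa uw_j$.
\end{proof}

Let $\beta$ be standard Brownian motion. By \eqref{E:psi}, the invariance
principle and Lemma~\ref{L:couple},
\begin{equation}\label{E:BM}
(W_{\lfloor s\ell\rfloor}/u)_{s\ge0}\ \text{ and }\
(U_{\lfloor s\ell\rfloor}/u)_{s\ge0}\quad\text{converge in law to}\quad
(\beta_s+as)_{s\ge0}.
\end{equation}

The \emph{pool} is the set of discovered, untested vertices. The
\emph{standard} exploration makes a test whenever the pool is nonempty, and
restarts otherwise. Then $U_j$ is the size of the pool minus the number of
restarts, and the pool lies in the hull of the latest root.

Let $X_m$ be the sequence of roots among the first $m$ restarts; it is
independent of $\Gamma$. Let $\tau_m$ be the first time at which $U=-m$. At
that time exactly $m$ restarts have been made and the pool is empty. So all
neighbours of roots, and of discovered vertices of $\Gamma$, have been
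discovered. Thus $R_{\tau_m}=H(X_m)$ and
\begin{equation}\label{E:tau}
|H(X_m)|=\tau_m-m .
\end{equation}
No restart is made while $U>0$. Consequently:
\begin{equation}\label{E:exc}
\begin{gathered}
\text{if $U_j>0$ for $k$ consecutive times $j<\tau_m$,}\\
\text{then $|H(v)|\ge k$ for some $v\in X_m$.}
\end{gathered}
\end{equation}

Given a horizon $J$, call a component $C$ \emph{large} if $|\bar C|\ge J/2$.
Let $Z$ be the number of vertices in large components of $\Gamma$.

\begin{lemma}\label{L:size}
If $a=1$, then $Z\sim2\eps N$ a.s., for every horizon.
\end{lemma}

\begin{proof}
Since $\psi(-1/2)\to-3/8$, the process
$\exp\big(-W_j/(2u)+j/(3\ell)\big)$ is a supermartingale. Together with
Lemma~\ref{L:couple}, this shows that for $1\le x\le J/\ell$,
\begin{equation}\label{E:env}
\PP\big(U_j/u\ge0.6\,j/\ell-3x\text{ for all }j\le J\big)\ge1-5e^{-x}.
\end{equation}
In particular, a.s.\ $U_j>0$ for $\ell\log\Omega<j\le J$.

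Fix $y>0$ and let $m=\lceil yu\rceil$. The process $\beta_s+s$ hits $-y$ with
probability $e^{-2y}$. By \eqref{E:BM}, and \eqref{E:env} with large fixed
$x$, we have $\PP(\tau_m\le\ell\log\Omega)\to e^{-2y}$. By \eqref{E:tau} and
\eqref{E:exc}, a.s.\ exactly one of the following holds:
\begin{equation}\label{E:dich}
|H(X_m)|\le\ell\log\Omega,\quad\text{or}\quad
X_m\text{ meets a large component of }\Gamma\cup X_m .
\end{equation}
The first alternative has probability $e^{-2y}+o(1)$.

The number $r$ of roots in $X_m$ is binomial, and $r\sim y/\eps$ a.s. By
Lemma~\ref{L:sample}, $\E(1-Z/|\Gamma|)^r\to e^{-2y}$. This holds for all
$y>0$, so the Laplace transform of $-\eps^{-1}\log(1-Z/|\Gamma|)$ converges
to that of the constant $2$. The lemma follows.
\end{proof}

\section{Small components}\label{S:small}

In this section $0<\delta<1/2$ is fixed.

\begin{lemma}\label{L:upper}
If $a=-1$, then a.s.\ every component has at most
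$(2+2\delta)\eps^{-2}\log\Omega$ vertices. If $a=1$ and $J$ is a horizon, the
same holds for every component that is not large.
\end{lemma}

\begin{proof}
Put $m=\lceil u\rceil$, $j_0=\lceil(2+\delta)\ell\log\Omega\rceil$ and
$x=j_0/\ell$. If $a=-1$, put $J=\infty$. We claim that
\begin{equation}\label{E:gap}
\PP(j_0<\tau_m\le J)=o(1/\Omega).
\end{equation}
For $a=-1$ the probability is at most
$\PP(W_{j_0}>-m)\le e^{2+\psi(1)x}$, and $\psi(1)\to-1/2$.

For $a=1$ apply Lemma~\ref{L:couple}. Outside an event of probability
$4e^{-x}$, the event in \eqref{E:gap} forces $W_j/u\le2\kappa j/\ell$ for
some $j>j_0$. At that time the martingale $\exp(-W_j/u-\psi(-1)j/\ell)$ is at
least $e^{(1/2-3\kappa)x}$. Doob's inequality, with $\kappa$ small, proves
\eqref{E:gap}.

Call a component \emph{bad} if it violates the lemma. We have
$\eps^{-2}\log\Omega\gg n$, as one sees by treating $\eps\ge1/n$ and
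$\eps<1/n$ separately. By \eqref{E:cher} and a union bound, a.s.\ every bad
component $C$ has $j_0<|\bar C|<J/2$.

Let $\tilde X$ consist of $r$ uniform vertices of $\Gamma$, where $r$ is
binomial with parameters $m$ and $q$. Let $\pi(\Gamma)$ be the conditional
probability that $1/(2\eps)\le r\le2/\eps$, that the entries are distinct,
and that $|H(\tilde X)|\le j_0$. Then $\pi(\Gamma)\ge1/10$ a.s. For $a=-1$
this follows from \eqref{E:gap} and Lemma~\ref{L:sample}. For $a=1$,
\eqref{E:dich} and Lemmas~\ref{L:sample} and~\ref{L:size} show that
$\pi(\Gamma)\to e^{-2}$ in probability.

Suppose that $\Gamma$ is typical, has these a.s.\ properties, and contains a
bad component $C$. Consider the event that $r\le2/\eps$, one entry of
$\tilde X$ lies in $C$, and the others are distinct with a joint hull of size
at most $j_0$. The others then avoid $C$. So this event has conditional
probability at least
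\[
\frac1{2\eps}\,\frac{|C|}{|\Gamma|}\,\pi(\Gamma)\ge\frac1\Omega .
\]
It implies that all entries are distinct and that
$j_0<|H(\tilde X)|\le J-m$. By the first assertion of Lemma~\ref{L:sample}
and \eqref{E:tau}, a bad component exists with probability at most
$o(1)+2\Omega\,\PP(j_0<\tau_m\le J)=o(1)$.
\end{proof}

\begin{lemma}\label{L:lower}
If $a=\pm1$, the number of components with at least
$k=(2-2\delta)\eps^{-2}\log\Omega$ vertices tends to infinity in probability.
\end{lemma}

\begin{proof}
Put $\eta=\eps^2/\log\Omega$ and $\phi(s)=\one_{\{s\ge k\}}e^{-\eta s}$. Let
$Y(\Gamma)=\sum_C|C|\phi(|C|)$, where the sum is over components. Each
component contributes at most $1/\eta$. It therefore suffices to show that
$\eta\,\E Y\to\infty$ and that $Y\sim\E Y$ a.s.

\emph{Claim 1: $\E Y\ge c\,\eps^{-2}\Omega^{\delta/4}$ for some $c>0$.}
Let $x=(2-\delta)\log\Omega$ and $\gamma=\delta/100$. Let $f$ be the
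continuous function with $f(0)=0$ and slopes $1,0,-2$ on consecutive
intervals of lengths $\gamma x,x,\gamma x$. When $j/\ell$ lies in the
interval of slope $\sigma$, tilt the law of $\xi_j$ by the factor
$e^{(\sigma-a)\xi_j/u}$.

By \eqref{E:psi} and Doob's inequality, under the tilted law a.s.\
$W_j/u=f(j/\ell)+o(x)$ uniformly on these intervals. On this event an
interval of slope $\sigma$ and length $z$ contributes
$\exp(-(\sigma-a)^2z/2+o(x))$ to the likelihood ratio. So the original
probability of the event is at least $e^{-(1/2+7\gamma)x}$. Apply
Lemma~\ref{L:couple} with small $\kappa$ and with $2\log\Omega$ in the role
of its parameter $x$. We find that, with probability at least
$\Omega^{-1+\delta/3}$,
\[
|U_j/u-f(j/\ell)|\le\gamma x/10\qquad\text{for all }j\le(1+2\gamma)x\ell .
\]

Let $m=\lceil\gamma xu/2\rceil$. On this event $U$ is positive during the
middle interval, and $\tau_m/\ell$ lies in the last one. By \eqref{E:tau} and
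\eqref{E:exc}, some $v\in X_m$ has $x\ell-1\le|H(v)|\le2x\ell$. The expected
number of roots is $mq=O(x/\eps)$, so
\[
\PP\big(x\ell-1\le|H(0)|\le2x\ell\big)\ge\eps\,\Omega^{-1+\delta/4}.
\]
On the latter event $|C(0)|\ge|H(0)|/(n+1)\ge k$. By \eqref{E:cher}, also
$|C(0)|\le9/\eta$, except with probability at most $\eps/\Omega$. Since
$\E Y=\lambda V\,\E\phi(|C(0)|)$, Claim~1 follows.

\emph{Claim 2: $M:=\E(1-e^{-\eta|C(0)|})=O(\eps)$.}
Now let $m=\lceil u\rceil$, and let $\tau'_m$ be the hitting time of $-m$ by
$W$. It is a sum of $m$ independent copies of $\tau_1'$, and
$\tau_1'\ge\tau_1$. By \eqref{E:BM}, $\E e^{-\tau'_m/\ell}$ is bounded away
from $0$. Hence $\E(1-e^{-\tau_1/\ell})=O(1/u)$. The first restart succeeds
with probability $q$, so \eqref{E:tau} gives
$\E\min(1,|H(0)|/\ell)=O(1/(qu))=O(\eps)$. By Wald's identity,
\[
M\le\PP(|H(0)|>\ell)+\eta\big(1+\lambda\,\E\min(|H(0)|,\ell)\big)=O(\eps).
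\]

\emph{Claim 3: $\E Y(\Gamma\setminus R)\le\E Y+n\lambda^2|R|M^2/\eta$ for
every fixed set $R$.}
As in \cite{AB}, colour the vertices green independently, with probability
$1-e^{-\eta}$. For $s\le s'$ we have
$\phi(s)-\phi(s')\le e^{-\eta s}-e^{-\eta s'}$. So it suffices to bound the
expected total size of those components $S$ of $\Gamma\setminus R$ that have
no green vertex but are joined to one in $\Gamma$.

A joining path leaves $S$ for the last time at some
$w\in R\cap\bar S$, and from there it avoids $\bar S\setminus R$. Given $S$,
this has probability at most $\lambda M$ for each $w$. Let $S_v$ be the
component of a neighbour $v$ of $w$ in $\Gamma\setminus R$, possibly empty.
Then
\[
\E|S_v|e^{-\eta|S_v|}\le\eta^{-1}\E(1-e^{-\eta|S_v|})\le\lambda M/\eta .
\]
Summing over $w$ and $v$ proves Claim~3.

Given that $C$ is a component, the vertices outside $\bar C$ remain
independent. Claim~3 with $R=\bar C$ therefore gives
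\[
\operatorname{Var}Y\le(1+2M^2/\eta)\,\E\sum_C|C|^2\phi(|C|).
\]
Put $k_1=\eta^{-1}\log\Omega$. Since $\PP(|C(0)|>k_1)\le2M$, the last
expectation is at most
$k_1\E Y+2\lambda VMk_1/\Omega\le2k_1\E Y$. Thus
$\operatorname{Var}Y=O(\eps^{-2}\log^3\Omega)\,\E Y$. By Claim~1 this is
$o((\E Y)^2)$, and Chebyshev's inequality finishes the proof.
\end{proof}

\section{Vertex boundaries and paths}\label{S:paths}

Let $a=1$. We show that the large components are essentially a single
component.

\begin{lemma}\label{L:mergeI}
In Case I, with $J=\lceil\ell\Omega^{3/4}\rceil$, a.s.\ some large component
has $(1-o(1))Z$ vertices.
\end{lemma}

\begin{proof}
Run an exploration for $2J$ steps, giving the odd steps colour $1$ and the
even steps colour $2$. Each colour follows the standard rule with its own
pool, which consists of the untested vertices discovered in steps of that
colour. Each colour has its own walks $U$ and $W$. The two walks $W$ are
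independent, and each difference $W-U$ is at most the total difference, to
which Lemma~\ref{L:couple} applies. Hence \eqref{E:env} holds for each
colour, and \eqref{E:BM} holds jointly, with independent limits.

Let $X^1,X^2$ be the roots among the first $\lceil u\rceil$ restarts of each
colour, sampled in advance. Let $P_1,P_2$ be the final pools and $R=R_{2J}$.
As in Lemma~\ref{L:size}, the following holds with probability at least
$(1-e^{-2})^2-o(1)$. For $c=1,2$ there is $x_c\in X^c$ with
\begin{equation}\label{E:pools}
P_c\subset H(x_c),\qquad|H(x_c)|\ge J/2,\qquad|P_c|\ge J/(2L).
\end{equation}
Call $v\in P_1$ and $w\in P_2$ \emph{linked} if both lie in $\Sigma$ and they
are joined by a path with interior in $\Gamma^0\setminus R$. Let $Y$ be the
number of linked pairs. We show that, up to an event of probability $o(1)$,
\eqref{E:pools} implies $Y>0$.

\emph{First moment.} By Lemma~\ref{L:couple}, a.s.\ $|R|\le20J$ and
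$\Phi(R)=o(J/L)$. So only $o(J/L)$ vertices $v\in R$ have
$(t*\one_R)(v)>1/20$. Put
\[
\mathcal B=\{z:\ T(z)<\chi/(2V)\ \text{ or }\ (G*G)(z)>\chi/(20V)\}.
\]
By \eqref{E:fine} and $\|T\|_1=\chi$, the first condition holds for at most
$2(n^{-1/4}+g/\chi)V$ vertices. The second holds for at most $20g^2V/\chi$.
As $\chi\ge ng^3$ in Case I, we have $|\mathcal B|=O(n^{-1/4}V)$.

For $w\in R_{j-1}$, the conditional expectation of
$|B_j^*\cap(w+\mathcal B)|$ is at most
$q(1+\|T*\one_{\mathcal B}\|_\infty/\lambda_0)=O(n^{-1/4})$, by
\eqref{E:conv}. Also $\E|R_j|\le2j$. So the expected number of pairs $v,w$
discovered in different steps with $v-w\in\mathcal B$ is
$O(n^{-1/4}J^2)=o(J^2/L^2)$.

Consequently, a.s.\ on \eqref{E:pools}, at least half of the pairs in
$P_1\times P_2$ satisfy $v-w\notin\mathcal B$ and have $t*\one_R\le1/20$ at
both $v$ and $w$. For such a pair, $G\le t\le G+2\chi/V$ gives
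\[
\sum_{z\in R}t(v-z)t(z-w)\le(G*G)(v-w)+\frac{2\chi}V\cdot\frac2{20}
\le\frac{\chi}{4V}.
\]
Given $\mathcal F_{2J}$, by BK, the pair is linked with probability at least
\[
\frac{q^2}{\lambda_0}\Big(t(v-w)-\sum_{z\in R}t(v-z)t(z-w)\Big)
\ge\frac{q^2\chi}{4\lambda_0V}.
\]
Since $qJ/L\sim\Omega^{3/4}/\eps$, we get
$\E(Y\mid\mathcal F_{2J})\ge c'\,\Omega^{1/2}/L$ for a constant $c'>0$.

\emph{Variance.} Let $P=P_1\cup P_2$ and $F=(q/\lambda_0)\,t*\one_P$. As
$|P|\le V/\chi$, we have $F\le F_1+4/\chi$, where $F_1=(2/\chi)G*\one_P$.
Here $F_1\le2g/\chi$, and $T*F_1\le6g^2/\chi$ by \eqref{E:conv}. Thus
\[
\|T*F\|_\infty=O(1),\qquad\|T*(F^2)\|_\infty=O(1/\chi).
\]
By BK, the conditional variance of $Y$ is at most the expected number of
ordered pairs of linked pairs that admit intersecting paths. Identical pairs
contribute $\E(Y\mid\mathcal F_{2J})$. Otherwise some $v\in P\cap\Sigma$ is
joined, by a tree with interior in $\Gamma^0\setminus R$, to two or three
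other vertices of $P\cap\Sigma$. Summing over the branch points and the tree
shapes bounds this contribution by
\[
q|P|\big(1+3\|T*F\|_\infty\big)\|T*(F^2)\|_\infty
=O(qJ/\chi)=O(L^2\Omega^{3/4}).
\]
This is $o(\Omega/L^2)$. Chebyshev's inequality shows that $Y>0$ with
conditional probability $1-o(1)$.

\emph{Conclusion.} If \eqref{E:pools} holds and $Y>0$, then $x_1$ and $x_2$
lie in the same large component of $\Gamma\cup X^1\cup X^2$. By
Lemma~\ref{L:sample} we may pass to two independent samples from $\Gamma$,
each of size $(1+o(1))/\eps$. They meet a common large component with
probability at least $(1-e^{-2})^2-o(1)$. By Lemma~\ref{L:size}, the
probability that each meets some large component is $(1-e^{-2})^2+o(1)$.

Consider the event that each sample has exactly one entry in a large
component, and that these two components differ. By the above it has
probability $o(1)$. Its probability also equals
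\[
(2e^{-2})^2\,\E\Big(1-\sum_{C\text{ large}}|C|^2/Z^2\Big)+o(1).
\]
So the sum tends to $1$ in probability, which proves the lemma.
\end{proof}

In Case II we use the two-round exposure of \cite{AKS}, with short paths as
in \cite{R}.

\begin{lemma}\label{L:mergeII}
In Case II, let $J=n^A$ with $A$ a sufficiently large constant. Then a.s.\
there is exactly one large component.
\end{lemma}

\begin{proof}
Put $k=n^{802}$. Obtain $\Gamma'$ from $\Gamma$ by deleting each vertex
independently with probability $1/k$. Then $\Gamma'$ also satisfies
\eqref{E:assume} with $a=1$. By Lemma~\ref{L:upper}, a.s.\ all its components
of size at least $k$ are large. Large components have at least $n^{A-2}$
vertices.

\emph{Claim 1: a.s.\ each large component of $\Gamma$ contains one of
$\Gamma'$.} From a rooted spanning tree, repeatedly remove a minimal branch
with at least $k$ vertices. Such a branch has at most $nk$ vertices. So a
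large component contains $n^2$ disjoint connected sets of size $k$. Each
survives with probability at least $1/4$, and $V(3/4)^{n^2}\to0$.

\emph{Claim 2: for a constant $r$ independent of $A$, a.s.\ every vertex is
within distance $r$ of a large component of $\Gamma'$.} Fix a vertex $v$ and
make $n^{403}$ trials. In a trial, pick $y$ uniformly at distance $r$ from
$v$. Search its component in $\Gamma'$ by a translation invariant rule, and
stop with success when $k$ vertices have been found. A trial inspects at most
$(n+1)k$ vertices.

In a fresh configuration a trial succeeds with probability at least $\eps/n$,
by Lemma~\ref{L:size}. The fresh trial can be coupled with the real one so
that they agree unless it inspects a vertex seen in an earlier trial. Since
$y$ is uniform, this has probability at most
$n^{403}((n+1)k)^2/\binom nr\le\eps/(2n)$ for a suitable $r$. So all trials
fail with probability at most $e^{-n^2/2}$, and Claim~2 follows.

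Condition on a set $\Gamma'$ as in Claim~2. The other vertices belong to
$\Gamma$ independently, with probability at least $n^{-804}$. Assign each
vertex of the cube to a nearest large component of $\Gamma'$. Suppose these
components are not all joined in $\Gamma$. Then some family of $i\ge1$ of
them is not joined to the rest, and the set $S$ of vertices assigned to it
satisfies $in^{A-2}\le|S|\le V/2$.

At least $|S|$ edges leave a set $S$ of size at most $V/2$ \cite{Ha}. Each of
them extends to a path with at most $2r+2$ vertices from the family to
another large component, lying within distance $r$ of that edge. A greedy
choice gives at least $in^{A-2r-6}$ disjoint such paths. Each lies in
$\Gamma$ with probability at least $n^{-804(2r+2)}$. For large $A$, the
probability that none does is at most $e^{-in^2}$. There are at most $V^i$
families of size $i$, and $\sum_{i\ge1}V^ie^{-in^2}\to0$. Together with
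Claim~1 and Lemma~\ref{L:size}, this proves the lemma.
\end{proof}

\section{The largest components}\label{S:final}

\begin{proof}[Proof of the Theorem]
We first prove the conclusions of (a) and (b) under \eqref{E:assume}. For
$a=-1$ they are given by Lemmas~\ref{L:upper} and~\ref{L:lower}.

Let $a=1$. In Case II, Lemmas~\ref{L:size} and~\ref{L:mergeII} give a horizon
for which a.s.\ there is exactly one large component, of size
$(2+o(1))\eps N$. In Case I, Lemmas~\ref{L:size} and~\ref{L:mergeI} give a
component of this size, and show that all other components satisfy
$|\bar C|=o(\eps V)=o(\ell\Omega)$. Hence there is a horizon for which a.s.\
none of the others is large. In both cases Lemma~\ref{L:upper} bounds the
other components by $(2+o(1))\eps^{-2}\log\Omega$, which is $o(\eps N)$.
Lemma~\ref{L:lower} supplies the matching lower bound for each fixed $i\ge2$.

Next we compare $\lambda_*$ with $\lambda_c$. Recall that
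$\chi(\lambda)=\E\sum_C|C|^2/(\lambda V)$. For every sequence $\eps\to0$ with
$\eps^3N\to\infty$, what we have just proved gives
$\chi((1+\eps)\lambda_*)\ge\eps^2N>N^{1/3}$ for large $n$. Thus
$\lambda_*\le\lambda_c\le(1+\eps)\lambda_*$ for every such sequence, which
means that
\[
\lambda_*\le\lambda_c\le(1+O(N^{-1/3}))\lambda_* .
\]
With Lemma~\ref{L:two} this proves \eqref{E:lc}. It also shows that
$(1\pm\eps)\lambda_c$ satisfies \eqref{E:assume} with $a=\pm1$. So (a) and
(b) hold.

For (c), let $\omega\to\infty$ with $\omega\le\log n$. By (a) and
monotonicity, a.s.\ $|C_n^{(1)}|\le3\omega N^{2/3}$. For the lower bound take
$\eps=\omega^{2k}N^{-1/3}$ with $1\le k\le i$. Then \eqref{E:assume} holds
with $a=0$, and $\ell=nN^{2/3}\omega^{-4k}$. Let $m=\lceil u\rceil$.

With probability one, Brownian motion hits $-1$ and is positive on some
interval before doing so. By \eqref{E:BM}, a.s.\ $\tau_m\le\omega\ell$ and
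$U$ is positive at more than $\ell/\omega$ consecutive times before $\tau_m$.
By \eqref{E:tau}, \eqref{E:exc} and Lemma~\ref{L:sample}, a.s.\ $\Gamma$ has
a component $C$ with $\ell/\omega<|\bar C|\le\omega\ell$. These ranges are
disjoint for $k=1,\dots,i$. Hence a.s.\
$|C_n^{(i)}|\ge N^{2/3}\omega^{-4i-2}$. Since $\omega$ may grow arbitrarily
slowly, (c) follows.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AB} M.~Aizenman and D.~J.~Barsky, Sharpness of the phase transition
in percolation models, \emph{Comm. Math. Phys.} 108 (1987).
\bibitem{AN} M.~Aizenman and C.~M.~Newman, Tree graph inequalities and
critical behavior in percolation models, \emph{J. Stat. Phys.} 36 (1984).
\bibitem{AKS} M.~Ajtai, J.~Koml\'os and E.~Szemer\'edi, Largest random
component of a $k$-cube, \emph{Combinatorica} 2 (1982).
\bibitem{Al} D.~Aldous, Brownian excursions, critical random graphs and the
multiplicative coalescent, \emph{Ann. Probab.} 25 (1997).
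\bibitem{BBN} A.~Blanc-Renaudie, N.~Broutin and A.~Nachmias, The scaling
limit of critical hypercube percolation, arXiv:2401.16365.
\bibitem{B} B.~Bollob\'as, The evolution of random graphs,
\emph{Trans. Amer. Math. Soc.} 286 (1984).
\bibitem{BKL92} B.~Bollob\'as, Y.~Kohayakawa and T.~\L uczak, The evolution
of random subgraphs of the cube, \emph{Random Structures Algorithms} 3
(1992).
\bibitem{BKL94} B.~Bollob\'as, Y.~Kohayakawa and T.~\L uczak, On the
evolution of random Boolean functions, in \emph{Extremal Problems for Finite
Sets}, Bolyai Soc. Math. Stud. 3 (1994).
\bibitem{BCHSS} C.~Borgs, J.~T.~Chayes, R.~van der Hofstad, G.~Slade and
J.~Spencer, Random subgraphs of finite graphs I--III, arXiv:math/0401069,
math/0401070, math/0401071.
\bibitem{DK} S.~Diskin and M.~Krivelevich, Supercritical site percolation on
the hypercube: small components are small, arXiv:2204.05074.
\bibitem{DKM} S.~Diskin, M.~Krivelevich and I.~Markbreit, Supercritical site
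percolation on regular graphs, arXiv:2603.19038.
\bibitem{G} G.~Grimmett, \emph{Percolation}, 2nd ed., Springer, 1999.
\bibitem{Ha} L.~H.~Harper, Optimal assignments of numbers to vertices,
\emph{J. Soc. Indust. Appl. Math.} 12 (1964).
\bibitem{HM} M.~Heydenreich and K.~Matzke, Critical site percolation in high
dimension, arXiv:1911.04159.
\bibitem{HN} R.~van der Hofstad and A.~Nachmias, Hypercube percolation,
\emph{J. Eur. Math. Soc.} 19 (2017).
\bibitem{HuN} T.~Hulshof and A.~Nachmias, Slightly subcritical hypercube
percolation, arXiv:1612.01772.
\bibitem{L} T.~\L uczak, Component behavior near the critical point of the
random graph process, \emph{Random Structures Algorithms} 1 (1990).
\bibitem{R} C.~M.~Reidys, Large components in random induced subgraphs of
$n$-cubes, arXiv:0704.2868.
\end{thebibliography}
\end{document}
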